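\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\A{{\cal A}}
\def\eps{\varepsilon}

\begin{document}
\title{Centrally Symmetric Zoll Convex Bodies are Symplectic Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\it {\bf Abstract:} We prove, in every dimension, that a smooth centrally symmetric convex body whose characteristics are all closed with the same action is the image of a Euclidean ball under a symplectomorphism of $\R^{2n}$. The proof is based on the dual action principle. We also give some applications.}

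\section{Introduction and Results}

Can one recognize a symplectic ball from the dynamics on its boundary? We answer this question for centrally symmetric convex bodies. Our tool is the variational formula from which Artstein-Avidan and Ostrover~\cite{AO} derived their Brunn-Minkowski inequality for capacities. We first recall this formula, then describe the problem, and then state the results.

\subsection{The Dual Action Principle}

Identify $\R^{2n}$ with $\C^n$, let $\langle\cdot,\cdot\rangle$ be the real inner product, and put $\omega(u,v)=\langle iu,v\rangle$. The action of a $2\pi$-periodic loop $z(t)=\sum_j z_je^{ijt}$ is
\begin{equation}\label{action}
\A(z)=\frac12\int_0^{2\pi}\omega(z,\dot z)\,dt=\pi\sum_{j\in\Z} j\,|z_j|^2 .
\end{equation}
It is unchanged by translations and by orientation preserving reparametrizations.

Let $K$ be a convex body with $C^\infty$ boundary and with the origin in its interior. Denote its gauge function by $\|\cdot\|_K$ and its support function by $h_K$. The functions
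$$H=\tfrac12\|\cdot\|_K^2, \qquad H^*=\tfrac12h_K^2$$
are Legendre transforms of each other. Thus $H(x)+H^*(y)\ge\langle x,y\rangle$, with equality exactly when $y=\nabla H(x)$. By homogeneity, $\langle x,\nabla H(x)\rangle=2H(x)$ and $H^*(\nabla H(x))=H(x)$.

We write $\varphi_t$ for the flow of $\dot x=i\nabla H(x)$ on $\C^n\setminus\{0\}$. Its orbits on $\partial K$ are the {\it characteristics} of $K$, and the action of a closed one is half its period. The least such action is the Ekeland-Hofer-Zehnder capacity $c(K)$, and a closed characteristic which attains it is a {\it capacity carrier}. The capacity extends continuously to all convex bodies.

The following form of Clarke's dual action principle~\cite{C} is the case $p_1=p_2=2$ of Proposition~2.1 in~\cite{AO}, applied to the loop $-iz$ (see also~\cite{HZ}).

\begin{theorem}\label{dual}
If $c(K)=\pi$, then every $2\pi$-periodic loop $z$ of class $W^{1,2}$ satisfies
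\begin{equation}\label{clarke}
\A(z)\le\int_0^{2\pi}H^*(-i\dot z)\,dt .
\end{equation}
\end{theorem}

Every $2\pi$-periodic orbit $\gamma$ of $\varphi_t$ gives equality in~(\ref{clarke}), since both sides equal $\int_0^{2\pi} H(\gamma)\,dt$. In~\cite{AO} one fixes the loop in this inequality and varies the body. We shall fix the body and vary the loop.

\subsection{Zoll Convex Bodies}

A smooth convex body is called {\it Zoll} if all of its characteristics are closed and have the same action. Any convex body which is the image of a ball under a symplectomorphism is Zoll. The converse is a well-known problem.

\begin{question}\label{Q}
Is every Zoll convex body in $\R^{2n}$ symplectomorphic to a ball?
\end{question}

Zoll bodies arise as the smooth, positively curved local maximizers of the systolic ratio
$${\rm Sys}(K)=\frac{c(K)^n}{n!\,{\rm Vol}(K)},$$
see~\cite{APB},~\cite{ABHS},~\cite{AB}. Question~\ref{Q} is therefore tied to the equality case of Viterbo's conjecture ${\rm Sys}\le1$. That conjecture is false in general~\cite{HKO}, but remains open for centrally symmetric bodies (see~\cite{HKO},~\cite{CT}).

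In $\R^4$ the answer to Question~\ref{Q} is positive, by work of Abbondandolo, Bramham, Hryniewicz and Salom\~ao~\cite{ABHS}. In that dimension the space of characteristics is a two-sphere. In higher dimensions the answer is known for bodies which are $C^2$-close to a ball~\cite{AB},~\cite{ABE}, and for bodies whose characteristics are planar~\cite{KS}.

Beyond these cases, the known results are of a spectral or homological nature. Ginzburg, G\"urel and Mazzucchelli~\cite{GGM} characterized the Zoll property by spectral invariants, and Matijevi\'c~\cite{M1},~\cite{M2} did so by capacities. Mazzucchelli and Radeschi~\cite{MR} showed that a convex hypersurface with all characteristics closed resembles an ellipsoid in its action spectrum and in the homology of its strata. The difficulty is that the space of characteristics of a Zoll body is a priori only a symplectic manifold with the homotopy type of $\C P^{n-1}$. For $n\ge4$ no uniqueness theorem for such manifolds is available, and as far as we know even the diffeomorphism type had not been determined, with or without central symmetry.

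\subsection{Main Results}

Our main result answers Question~\ref{Q} for centrally symmetric bodies. No assumption is made on the curvature of the boundary or on the distance from a ball.

\begin{theorem}\label{MT}
For any $n$, a centrally symmetric Zoll convex body $K\subset\R^{2n}$ is mapped onto the closed Euclidean ball of capacity $c(K)$ by a symplectomorphism of $\R^{2n}$.
\end{theorem}

Multiplication by $-1$ may be replaced by any non-trivial root of unity. Theorem~\ref{MT} is the case $k=2$ of the following.

\begin{theorem}\label{MTk}
Let $k\ge2$ be an integer and $\rho=e^{2\pi i/k}$. Let $K\subset\C^n$ be a Zoll convex body with $\rho K=K$. Then there is a symplectomorphism $\Phi$ of $\C^n$ which commutes with $\rho$ and maps $K$ onto $\{\pi|z|^2\le c(K)\}$. Moreover, $\Phi$ conjugates the flow $\varphi_t$ on $\partial K$ to the corresponding Hopf flow.
\end{theorem}

The idea is to send a point to the first Fourier coefficient of its orbit. In a Zoll body {\it every} orbit gives equality in~(\ref{clarke}), so the second variation of~(\ref{clarke}) has a sign along each of them. We test this on an infinite sequence of variations and add the results with suitable weights. The outcome is that the first Fourier coefficient is a diffeomorphism, and that the complex structure which it induces tames $\omega$. Moser's argument then applies.

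The first consequence is immediate from Theorem~\ref{MTk}.

\begin{corollary}\label{cor1}
For $K$ as in Theorem~\ref{MTk}, the space of characteristics is symplectomorphic to $\C P^{n-1}$ with a multiple of the Fubini-Study form. All normalized symplectic capacities of $K$, including the Gromov width, equal $c(K)$.
\end{corollary}

Next, denote by $c_1\le c_2\le\ldots$ the Gutt-Hutchings capacities. On convex bodies $c_1=c$.

\begin{corollary}\label{cor2}
Let $K=\rho K$ be a convex body with smooth, positively curved boundary. The following are equivalent:
\begin{enumerate}
\item[(a)] $K$ is the image of a ball under a symplectomorphism of $\C^n$.
\item[(b)] $c_1(K)=c_n(K)$.
\item[(c)] $K$ is a local maximizer of ${\rm Sys}$, in the $C^\infty$ topology, among smooth $\rho$-invariant convex bodies.
\end{enumerate}
\end{corollary}

We stress that Question~\ref{Q} remains open for bodies without symmetry; Remark~\ref{nosym} indicates where our proof needs it. One part of the picture does hold for every convex body, smooth or not: the first Fourier coefficient of a capacity carrier never vanishes. Recall from~\cite{M2} that the {\it systolic index} of $K$ is the Fadell-Rabinowitz index of the space of its (generalized) capacity carriers, translated to have mean zero.

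\begin{proposition}\label{index}
The systolic index of any convex body in $\R^{2n}$ is at most $n$.
\end{proposition}

\noindent {\bf Structure of the paper:} Section~\ref{sec-ingredient} contains the inequality for the first Fourier coefficient on which everything rests. We deduce Theorem~\ref{MTk} from it in Section~\ref{sec-proof}. Corollary~\ref{cor2} and Proposition~\ref{index} are proved in Section~\ref{sec-cor}. The proof of a lemma on the symmetry of the orbits is postponed to Section~\ref{sec-lemma}.

\section{The Main Ingredient}\label{sec-ingredient}

In this section, and in Sections~\ref{sec-proof} and~\ref{sec-lemma}, the body $K$ is as in Theorem~\ref{MTk}. Its barycenter is fixed by $\rho$, so the origin is an interior point. After a dilation we may assume that $c(K)=\pi$. Then $\varphi_t$ is a $2\pi$-periodic flow on $X=\C^n\setminus\{0\}$ which commutes with $\rho$ and with positive dilations. Put
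$$T=\frac{2\pi}{k},\qquad \kappa=\frac{\sin(\pi/k)}{\pi/k},$$
and define
\begin{equation}\label{F}
F_s(x)=\frac1T\int_0^Te^{-it}\varphi_{st}(x)\,dt,\qquad x\in X,\ \ 0\le s\le1 .
\end{equation}

\begin{proposition}\label{main-prop}
For every $x\in X$ and $s\in[0,1]$, the real linear map $L=DF_s(x)$ satisfies
\begin{equation}\label{key}
|La-iLb|^2\ge4\kappa^2\,\omega(a,b)\qquad\mbox{for all } a,b\in\C^n .
\end{equation}
\end{proposition}

The constant cannot be improved: $F_0$ is multiplication by $\kappa e^{-i\pi/k}$, and for this map $b=ia$ gives equality.

The proof starts from the following fact, which is proved in Section~\ref{sec-lemma}. It is a version, for bodies which need not be strictly convex, of the theorem of Akopyan and Karasev~\cite{AK} that capacity carriers inherit the symmetry of the body.

\begin{lemma}\label{sym}
One has $\varphi_T(x)=\rho x$ for every $x\in X$.
\end{lemma}

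Call a loop $z$ {\it twisted} if $z(t+T)=\rho z(t)$. Equivalently, its Fourier series involves only frequencies in $1+k\Z$. Since $0\notin1+k\Z$, every twisted loop has a unique twisted primitive. By Lemma~\ref{sym}, all the orbits of the flow are twisted.

\begin{definition}\label{adm}
A smooth path $\Psi:\R\to{\rm Sp}(2n)$ with $\Psi(t+T)=\rho\Psi(t)$ is called admissible if, for every smooth $T$-periodic $W:\R\to\C^n$, the twisted primitive $Y$ of $\Psi\dot W$ satisfies
$$\A(Y)\le\A(W).$$
Both actions are taken over $[0,2\pi]$.
\end{definition}

This condition expresses the sign of the second variation of~(\ref{clarke}). The second variation on antiperiodic loops was used by Dell'Antonio, D'Onofrio and Ekeland~\cite{DDE} to find an elliptic orbit on a symmetric convex hypersurface.

\begin{lemma}\label{second}
For every $x\in X$, the path $\Psi(t)=D\varphi_t(x)$ is admissible.
\end{lemma}

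\begin{proof}
All integrals are over $[0,2\pi]$. Let $\gamma(t)=\varphi_t(x)$ and let $S(t)$ be the Hessian of $H$ at $\gamma(t)$, so that $\dot\Psi=iS\Psi$. Lemma~\ref{sym} gives $\Psi(t+T)=\rho\Psi(t)$. Given $W$, the loop $\eta=\Psi W$ is twisted.

For small $\eps$ put $\gamma_\eps=\gamma+\eps\eta$, and let $z_\eps$ be the twisted primitive of $i\nabla H(\gamma_\eps)$. Then $z_\eps=\gamma+\eps\zeta+O(\eps^2)$ in the $C^1$ norm, where $\zeta$ is the twisted primitive of $iS\eta$. By Euler's formula,
$$\omega(\gamma,\dot z_\eps)=\langle\gamma_\eps-\eps\eta,\nabla H(\gamma_\eps)\rangle=2H(\gamma_\eps)-\eps\langle\eta,\nabla H(\gamma_\eps)\rangle .$$
Since $\A$ is a quadratic form and $\A(\gamma)=\int H(\gamma)$, we get
\begin{eqnarray*}
\A(z_\eps)&=&\A(z_\eps-\gamma)+\int\omega(\gamma,\dot z_\eps)-\A(\gamma)\\
&=&\A(z_\eps-\gamma)+\int\Big(2H(\gamma_\eps)-\eps\langle\eta,\nabla H(\gamma_\eps)\rangle-H(\gamma)\Big).
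\end{eqnarray*}
On the other hand, (\ref{clarke}) gives $\A(z_\eps)\le\int H^*(\nabla H(\gamma_\eps))=\int H(\gamma_\eps)$. Therefore
$$\A(z_\eps-\gamma)\le\int\Big(H(\gamma)-H(\gamma_\eps)+\eps\langle\eta,\nabla H(\gamma_\eps)\rangle\Big)=\frac{\eps^2}2\int\langle S\eta,\eta\rangle+O(\eps^3).$$
Dividing by $\eps^2$ and letting $\eps\to0$, we obtain
\begin{equation}\label{hess}
\A(\zeta)\le\frac12\int\langle S\eta,\eta\rangle .
\end{equation}

Now $\dot\eta=iS\eta+\Psi\dot W$, so $\eta=\zeta+Y$ by the uniqueness of twisted primitives. As $\Psi(t)$ is symplectic, $\omega(\eta,\dot Y)=\omega(W,\dot W)$. Hence $\A(\eta)=\frac12\int\langle S\eta,\eta\rangle+\A(W)$, and
$$\A(\zeta)=\A(\eta)-\int\omega(\eta,\dot Y)+\A(Y)=\frac12\int\langle S\eta,\eta\rangle-\A(W)+\A(Y).$$
Together with~(\ref{hess}), this gives $\A(Y)\le\A(W)$.
\end{proof}

The next statement no longer involves the body $K$.

\begin{proposition}\label{fourier}
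If $\Psi$ is admissible, then $L=\frac1T\int_0^Te^{-it}\Psi(t)\,dt$ satisfies~$(\ref{key})$.
\end{proposition}

\begin{proof}
Fix $a,b\in\C^n$ and consider the twisted loops
$$p=\Psi a-i\Psi b,\qquad q=\Psi a+i\Psi b .$$
Let $p_j,q_j$ be their Fourier coefficients. All sums over $j$ below are over $1+k\Z$. Note that $p_1=La-iLb$. At every time $|p|^2-|q|^2=4\omega(\Psi a,\Psi b)=4\omega(a,b)$, so by Parseval's identity
\begin{equation}\label{pars}
\sum_j|p_j|^2-\sum_j|q_j|^2=4\omega(a,b).
\end{equation}

Let $l\in k\Z\setminus\{0\}$ and take $W(t)=a\cos lt+b\sin lt$ in Definition~\ref{adm}. Then
$$\A(W)=\pi l\,\omega(a,b),\qquad \Psi\dot W=\frac{il}2\big(e^{ilt}p-e^{-ilt}q\big).$$
By~(\ref{action}), the inequality $\A(Y)\le\A(W)$ reads
$$\sum_j\frac{|p_{j-l}-q_{j+l}|^2}{j}\le\frac{4\omega(a,b)}{l}.$$
Replacing $(a,b)$ by $(b,-a)$ keeps $\omega(a,b)$ and replaces $(p,q)$ by $(ip,-iq)$. So the same inequality holds with $p_{j-l}+q_{j+l}$ in the numerator. The average of the two inequalities is
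$$\sum_j\frac{|p_j|^2}{j+l}+\sum_j\frac{|q_j|^2}{j-l}\le\frac{4\omega(a,b)}{l},$$
which by~(\ref{pars}) may be written as
\begin{equation}\label{l-ineq}
\sum_j|p_j|^2\Big(\frac1l-\frac1{l+j}\Big)-\sum_j|q_j|^2\Big(\frac1l-\frac1{l-j}\Big)\ge0 .
\end{equation}

We multiply~(\ref{l-ineq}) by $l/(l+1)$, which is positive because $|l|\ge2$, and sum over $l\in k\Z\setminus\{0\}$. For an integer $m\notin k\Z$ set
$$\sigma(m)=\sum_{l\in k\Z}\frac{m}{(l+1)(l+m)} .$$
The term with $l=0$ equals $1$, and any other term equals $\frac l{l+1}\big(\frac1l-\frac1{l+m}\big)$. By the Cauchy-Schwarz inequality, the absolute values of the terms add up to at most $\pi^2|m|/3$. The coefficients $p_j,q_j$ decay rapidly, so we may interchange the sums. We obtain
$$\sum_j|p_j|^2\big(\sigma(j)-1\big)-\sum_j|q_j|^2\big(\sigma(-j)-1\big)\ge0 .$$
Using~(\ref{pars}) once more,
\begin{equation}\label{summed}
\sum_j\sigma(j)|p_j|^2\ge4\omega(a,b)+\sum_j\sigma(-j)|q_j|^2 .
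\end{equation}

It remains to evaluate $\sigma$. The partial fraction expansions of $\cot$ and of $1/\sin^2$ give
$$\sigma(1)=\frac1{\kappa^{2}},\qquad \sigma(m)=\frac\pi k\cdot\frac m{m-1}\Big(\cot\frac\pi k-\cot\frac{\pi m}k\Big)\quad\mbox{for } m\ne1 .$$
Thus $\sigma(j)=0$ for every $j\in1+k\Z$ other than $j=1$. For $j\in1+k\Z$ with $j\ne-1$ we have
$$\sigma(-j)=\frac{2\pi}k\cdot\frac j{j+1}\cot\frac\pi k\ge0 ,$$
and for $j=-1$, which occurs only when $k=2$, we have $\sigma(-j)=\kappa^{-2}>0$. Hence~(\ref{summed}) yields $\kappa^{-2}|p_1|^2\ge4\omega(a,b)$, which is~(\ref{key}).
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{main-prop}}]
Let $\Psi(t)=D\varphi_t(x)$, which is admissible by Lemma~\ref{second}. Let $\tau$ be an increasing diffeomorphism of $\R$ with $\tau(t+T)=\tau(t)+T$. Then $\Psi\circ\tau$ is admissible as well. Indeed, if $Y$ is the loop associated with the pair $(\Psi,W\circ\tau^{-1})$, then $Y\circ\tau$ is the loop associated with $(\Psi\circ\tau,W)$, and the action is invariant under reparametrization. By Proposition~\ref{fourier}, the map
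$$\frac1T\int_0^Te^{-it}\Psi(\tau(t))\,dt$$
satisfies~(\ref{key}). For $s\in[0,1]$, choose a sequence of such diffeomorphisms which converges pointwise on $(0,T)$ to the function $t\mapsto st$. By dominated convergence the corresponding maps tend to $DF_s(x)$, and~(\ref{key}) passes to the limit.
\end{proof}

\begin{remark}\label{nosym}{\rm
The symmetry is needed for the variations used above to exist. When $k=1$ the loop $\Psi\dot W$ may have non-zero mean, so that it has no periodic primitive. The weight $l/(l+1)$ then has a pole at $l=-1$, and $\kappa$ vanishes.}
\end{remark}

\section{Proof of the Main Result}\label{sec-proof}

We first translate inequality~(\ref{key}) into a statement about symplectic forms.

\begin{lemma}\label{tame}
A real linear map $L$ of $\C^n$ which satisfies~$(\ref{key})$ is invertible, and the form $(1-r)\omega+rL^*\omega$ is non-degenerate for every $r\in[0,1]$.
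\end{lemma}

\begin{proof}
Suppose that $La=0$. Applying~(\ref{key}) to the pair $(\mu a,b)$ gives $|Lb|^2\ge4\kappa^2\mu\,\omega(a,b)$ for all real $\mu$. Hence $\omega(a,b)=0$ for all $b$, and $a=0$.

Let $I=L^{-1}iL$. For $b=-Ia$ the left hand side of~(\ref{key}) vanishes, so $\omega(a,Ia)\ge0$. Also $L^*\omega(a,Ia)=|La|^2$. Thus for $r>0$ and $a\ne0$ the form in question is positive on the pair $(a,Ia)$. For $r=0$ it equals $\omega$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{MTk}}]
We call a map of $X$ {\it homogeneous} if it commutes with positive dilations. Let $\lambda=\frac12\omega(x,dx)$, so that $d\lambda=\omega$. A homogeneous symplectomorphism preserves $\omega$ and the radial vector field, and hence it preserves $\lambda$.

\medskip\noindent{\bf First step:} {\it The maps $F_s$ are diffeomorphisms of $X$.}
They are homogeneous, and $DF_s(x)$ is invertible by Proposition~\ref{main-prop} and Lemma~\ref{tame}. In particular $F_s(x)=DF_s(x)x\ne0$. Thus $F_s$ induces a local diffeomorphism of the sphere of rays, which is a covering map. This covering is homotopic to the rotation induced by $F_0$, so it has degree one and is a diffeomorphism. By homogeneity, $F_s$ is a diffeomorphism too.

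By Lemma~\ref{sym}, the function $t\mapsto e^{-it}\varphi_t(x)$ is $T$-periodic. It follows that
\begin{equation}\label{equiv}
F_1\circ\varphi_\theta=e^{i\theta}F_1\qquad\mbox{for all }\theta\in\R .
\end{equation}

\medskip\noindent{\bf Second step:} {\it Correcting $F_s$ to a symplectomorphism.}
We use Moser's method~\cite{Mo}. By Lemma~\ref{tame}, the forms
$$\omega_{s,r}=(1-r)\omega+rF_s^*\omega,\qquad s,r\in[0,1],$$
are symplectic on $X$. Define vector fields $Z_{s,r}$ by
$$\omega_{s,r}(Z_{s,r},\cdot)=\lambda-F_s^*\lambda .$$
They are invariant under dilations, so $|Z_{s,r}(x)|\le C|x|$ for some constant $C$. For each $s$ they therefore generate an isotopy $\chi_{s,r}$, $r\in[0,1]$, of homogeneous diffeomorphisms of $X$, starting at the identity. Cartan's formula gives $\partial_r(\chi_{s,r}^*\omega_{s,r})=0$. Hence
$$\Phi_s=F_s\circ\chi_{s,1},\qquad 0\le s\le1,$$
is a smooth path of homogeneous symplectomorphisms of $X$. All of them commute with $\rho$.

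We examine the two ends of this path. For $s=0$ we have $F_0^*\lambda=\kappa^2\lambda$. The fields $Z_{0,r}$ are then multiples of the radial field, $\chi_{0,1}$ is the dilation by $1/\kappa$, and $\Phi_0$ is multiplication by $e^{-i\pi/k}$.

For $s=1$, both $\lambda$ and $F_1^*\lambda$ are invariant under the flow, the latter by~(\ref{equiv}). So $\chi_{1,r}$ commutes with the flow, and
\begin{equation}\label{conj}
\Phi_1\circ\varphi_\theta=e^{i\theta}\Phi_1 .
\end{equation}
The value of $\lambda$ on the generator $i\nabla H$ of $\varphi_\theta$ is $H$, and its value on the generator of $e^{i\theta}$ is $\frac12|x|^2$. Since $\Phi_1$ preserves $\lambda$, we conclude that $H=\frac12|\Phi_1|^2$. Thus $\Phi_1$ maps $K\setminus\{0\}$ onto the punctured closed unit ball.

\medskip\noindent{\bf Third step:} {\it Smoothing at the origin.}
Define $V_s$ by $\partial_s\Phi_s=V_s\circ\Phi_s$. Since $\Phi_s$ preserves $\lambda$, the field $V_s$ is Hamiltonian: $V_s=i\nabla G_s$, where $G_s=\lambda(V_s)$ is homogeneous of degree two.

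Choose $\delta>0$ with $|\Phi_s(x)|>\delta$ for all $x\in\partial K$ and all $s$. Let $\beta$ be a smooth radial function which vanishes near the origin and equals $1$ for $|x|\ge\delta$. The Hamiltonian $\beta G_s$ is smooth on $\C^n$ and its gradient grows at most linearly, so it generates an isotopy $\Theta_s$ of $\C^n$. Put $\Phi=\Theta_1\circ\Phi_0$. This is a symplectomorphism of $\C^n$ which commutes with $\rho$.

If $x\notin{\rm int}\,K$, then the path $\Phi_s(x)$ stays in the region where $\beta=1$, and so $\Phi(x)=\Phi_1(x)$. Therefore $\Phi$ maps the complement of $K$ onto the complement of the closed unit ball, and hence maps $K$ onto this ball. The conjugacy on $\partial K$ is given by~(\ref{conj}).
\end{proof}

\section{Corollaries of the Main Theorem}\label{sec-cor}

\begin{proof}[{\bf Proof of Corollary~\ref{cor2}}]
By Theorem~\ref{MTk}, condition (a) holds if and only if $K$ is Zoll. We show the same for (b) and (c).

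A smooth, positively curved convex body is Zoll if and only if its first and $n$-th Ekeland-Hofer spectral invariants coincide~\cite{GGM}, and these invariants are its Gutt-Hutchings capacities~\cite{M1}. This settles (b). Every Zoll contact form is a local maximizer of the systolic ratio in the $C^3$ topology~\cite{AB}, so a Zoll body satisfies (c).

The converse is a standard perturbation argument (cf.~\cite{APB},~\cite{ABHS}), which we carry out within the $\rho$-invariant class. Suppose that $K$ is not Zoll. The union $\Sigma$ of its capacity carriers is then a closed, $\rho$-invariant, proper subset of $\partial K$. Choose a non-zero smooth function $f\ge0$ on $X$ which is $\rho$-invariant, homogeneous of degree two, and has support disjoint from $\Sigma$. For small $\eps>0$ the body $K_\eps=\{H+\eps f\le\frac12\}$ is convex, and its volume is smaller than that of $K$.

Suppose that $c(K_\eps)<c(K)$ along a sequence $\eps\to0$. The carriers of $K_\eps$ must then meet the support of $f$, since otherwise they would be closed characteristics of $K$. As $c(K_\eps)\to c(K)$, a subsequence of them converges to a carrier of $K$ which meets this support. This contradicts the choice of $f$. Hence ${\rm Sys}(K_\eps)>{\rm Sys}(K)$ for all small $\eps>0$, and (c) fails.
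\end{proof}

We turn to bodies which are neither symmetric nor smooth. The argument below reorders the velocities of a loop, a device used for polytopes by Haim-Kislev~\cite{HK}.

\begin{proof}[{\bf Proof of Proposition~\ref{index}}]
Normalize $c(K)=\pi$. By continuity, (\ref{clarke}) holds for $K$. A generalized capacity carrier $z$, in its Hamiltonian parametrization, is $2\pi$-periodic and gives equality in~(\ref{clarke}) with $\A(z)=\pi$. Consider the alternating function
$$\Delta_z(r,s,t)=\omega(z(r),z(s))+\omega(z(s),z(t))+\omega(z(t),z(r)).$$
For $r<s<t<r+2\pi$, form a new loop by interchanging the velocities of $z$ on the intervals $[r,s]$ and $[s,t]$. The right hand side of~(\ref{clarke}) does not change, and the action becomes $\A(z)-\Delta_z(r,s,t)$. Hence $\Delta_z(r,s,t)\ge0$. Moreover $\Delta_z\not\equiv0$, since $\A(z)\ne0$.

The analogous function for the unit circle is
$$\Delta_0(r,s,t)=\sin(s-r)+\sin(t-s)+\sin(r-t),$$
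and it is positive on the same triples. Therefore $\Delta_z\Delta_0$ is non-negative on the whole torus and is not identically zero. Expanding in Fourier series,
$$0<\int_{[0,2\pi]^3}\Delta_z\Delta_0=6\pi\int_{[0,2\pi]^2}\omega(z(r),z(s))\sin(s-r)\,dr\,ds=12\pi^3\big(|z_1|^2-|z_{-1}|^2\big).$$
Thus $z\mapsto z_1/|z_1|$ is a continuous $S^1$-equivariant map from the space of carriers to $S^{2n-1}$. The Fadell-Rabinowitz index does not decrease from the domain to the target of such a map, and the index of $S^{2n-1}$ is $n$.
\end{proof}

\section{Proof of Lemma~\ref{sym}}\label{sec-lemma}

There are three steps. The second is the cutting argument of~\cite{AK}, and the third replaces strict convexity by the Zoll property.

\medskip\noindent{\bf First step:} {\it A twisted loop $z$ which gives equality in~$(\ref{clarke})$ solves $\dot z=i\nabla H(z)$.}
Let $w$ be the twisted primitive of $i\nabla H(z)$, and put $z_\eps=(1-\eps)z+\eps w$ for $0<\eps<1$. By~(\ref{clarke}) and the convexity of $H^*$,
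$$\A(z_\eps)\le\int H^*(-i\dot z_\eps)\le(1-\eps)\A(z)+\eps\int H(z).$$
On the other hand,
$$\A(z_\eps)=\A(z)+\eps\int\omega(z,\dot w-\dot z)+O(\eps^2)=\A(z)+2\eps\Big(\int H(z)-\A(z)\Big)+O(\eps^2).$$
Comparing the terms of first order, we get $\int H(z)\le\A(z)$. Hence
$$\int\Big(H(z)+H^*(-i\dot z)-\langle z,-i\dot z\rangle\Big)\le\A(z)+\A(z)-2\A(z)=0 .$$
The integrand is non-negative, so it vanishes almost everywhere. This means that $-i\dot z=\nabla H(z)$.

\medskip\noindent{\bf Second step:} {\it Every orbit gives rise to a twisted orbit.}
Let $x\in\partial K$ and $\gamma(t)=\varphi_t(x)$. Cut $\gamma$ into the $k$ arcs which correspond to the intervals $I_\nu=[\nu T,(\nu+1)T]$, $0\le\nu<k$. Let $\xi_\nu=\gamma((\nu+1)T)-\gamma(\nu T)$ be the chord of the $\nu$-th arc, and let $a_\nu$ be the action of this arc closed up by its chord. Then
$$\A(\gamma)=\sum_\nu a_\nu+\A(P),$$
where $P$ is the closed polygon with vertices $P_\nu=\gamma(\nu T)$. Writing $P_\nu=\sum_{j=0}^{k-1}\rho^{j\nu}v_j$, we have
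$$\A(P)=\frac k2\sum_j|v_j|^2\sin\frac{2\pi j}k,\qquad\sum_\nu|\xi_\nu|^2=4k\sum_j|v_j|^2\sin^2\frac{\pi j}k .$$
It follows that
\begin{equation}\label{polygon}
\A(P)\le\frac14\cot\frac\pi k\,\sum_\nu|\xi_\nu|^2 ,
\end{equation}
with equality for polygons of the form $P_\nu=\rho^\nu v$.

Let $z^\nu$ be the twisted loop whose derivative agrees with $\dot\gamma$ on $I_\nu$. It consists of $k$ rotated and translated copies of the $\nu$-th arc, and their endpoints form a polygon of the special form just mentioned. Thus
$$\A(z^\nu)=ka_\nu+\frac k4\cot\frac\pi k\,|\xi_\nu|^2,$$
and~(\ref{polygon}) gives $\frac1k\sum_\nu\A(z^\nu)\ge\A(\gamma)=\pi$.

Since $H^*$ is $\rho$-invariant, $H^*(-i\dot z^\nu)=\frac12$ almost everywhere. So~(\ref{clarke}) gives $\A(z^\nu)\le\pi$ for every $\nu$, and equality must hold for each of them. By the first step, $z^0$ is an orbit of the flow. It lies on $\partial K$, because $H(z^0)=H^*(-i\dot z^0)=\frac12$. From $z^0(T)-z^0(0)=\xi_0$ and $z^0(T)=\rho z^0(0)$ we see that its initial point is
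$$R(x)=\frac{\varphi_T(x)-x}{\rho-1}.$$

\medskip\noindent{\bf Third step:} {\it Conclusion.}
Let $N=\{x\in\partial K:\varphi_T(x)=\rho x\}$. By the second step, $R$ maps $\partial K$ into $N$, and it is clearly the identity on $N$. Thus $N$ is a retract of the sphere $\partial K$, and in particular it is connected.

The set $N$ is also the fixed point set of $\rho^{-1}\varphi_T$, which is a diffeomorphism of $\partial K$ of finite order. Hence $N$ is a closed submanifold. Its dimension $d$ is positive, since it is invariant under the flow. The retraction shows that the non-zero group $H_d(N;\Z/2)$ injects into $H_d(S^{2n-1};\Z/2)$. This forces $d=2n-1$, so $N=\partial K$. The lemma follows by homogeneity. \hfill$\square$

\end{document}
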